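\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ie}{\emph{i.e.}\ }
\newcommand{\cf}{\emph{cf.}\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cH}{\mathcal{H}}
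\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\ra}{\rightarrow}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{Complete hyperk\"ahler manifolds with ALF asymptotics of cyclic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove classification and uniqueness results for complete hyperk\"ahler
manifolds of any dimension $4n$ that resemble, at large scales, the product of
$\R^{3n}$ with an $n$-torus. These spaces are the higher-dimensional
counterparts of ALF gravitational instantons of cyclic type. We show that each
of them carries a tri-Hamiltonian action of the $n$-torus. In dimension $8$ the
same conclusion holds for every complete hyperk\"ahler manifold that contains
no line and has asymptotic cone $\R^6$. We assume no symmetry, no decay of the
curvature and no finiteness of the topology. One consequence is a uniqueness
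theorem for the Lee--Weinberg--Yi family of metrics on $\R^{4n}$.

The proofs rest on properties of harmonic vector fields of slow growth. These
also give the sharp upper bound $3n$ for the dimension, modulo constants, of
the space of harmonic functions of linear growth on a complete hyperk\"ahler
$4n$-manifold without lines.
\end{abstract}

\maketitle

\section*{Introduction}

An ALF (asymptotically locally flat) gravitational instanton is a complete
hyperk\"ahler $4$-manifold whose end is fibred, with circle fibres of finite
length, over the complement of a ball in $\R^3$ or in $\R^3/\{\pm1\}$. The two
cases are known as cyclic and dihedral type. Minerbe \cite{Minerbe} proved that
in the cyclic case the approximate circle symmetry at infinity always comes
from an exact one. The metric therefore arises from the Gibbons--Hawking
ansatz, and it is either flat or multi-Taub--NUT. This theorem is one of the
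ingredients in the classification of gravitational instantons due to
Chen--Chen \cite{Chen:Chen} and Sun--Zhang \cite{Sun:Zhang}.

The subject of this paper is the corresponding problem in dimension $4n$. The
flat model is now $(\R^3\otimes\R^n)\times T^n$, and the role of the
Gibbons--Hawking metrics is played by \emph{hypertoric} manifolds, \ie complete
hyperk\"ahler $4n$-manifolds with an effective tri-Hamiltonian action of $T^n$.
These were classified by Bielawski \cite{Bielawski} when the Betti numbers are
finite and by Dancer--Swann \cite{Dancer:Swann} in general. A hypertoric
manifold is described by a family of affine subspaces of codimension $3$ in
$\R^3\otimes\R^n$, called flats, and by a non-negative symmetric matrix $b$; the
analogues of the multi-Taub--NUT metrics are those with $b>0$. The best-known
examples are the metrics on $\R^{4n}$ found by Lee--Weinberg--Yi \cite{LWY} on
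moduli spaces of monopoles, see also Gibbons--Rychenkova--Goto \cite{GRG}.
Hypertoric manifolds are also the abelian case of the ALF geometry expected on
Coulomb branches, \cf Bielawski--Foscolo \cite{Bielawski:Foscolo}.

These classifications take the torus action as a hypothesis. It is natural to
ask whether the action is forced by the geometry at infinity, and to our
knowledge this has remained open for every $n\geq2$. The new difficulty is that
the flats are no longer points. They extend to infinity, the torus fibration
degenerates along them and the curvature does not decay there. Hence there is
no smooth model outside a compact set on which to base a weighted analysis of
the kind used in dimension $4$.

\subsection*{Main results}

We say that a complete hyperk\"ahler $4n$-manifold is \emph{weakly ALF of
cyclic type} if it admits a Lipschitz map to $\R^3\otimes\R^n$ that behaves,
on average over large balls, like the moment map of the flat model (see
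Definition \ref{def:ALF}). The definition involves no torus fibration and no
curvature bound, and it says nothing about the geometry on sets of small
relative volume. Our first result extends Minerbe's theorem to all dimensions.

\begin{mtheorem}\label{mthm:ALF}
Every weakly ALF hyperk\"ahler manifold of cyclic type is hypertoric. Those
with finite Betti numbers are precisely the hypertoric manifolds with finitely
many flats and $b>0$.
\end{mtheorem}

In particular the only such metrics on $\R^{4n}$ are the Taub--NUT
deformations of flat space, \ie the Lee--Weinberg--Yi metrics with an arbitrary
positive definite matrix $b$ (Corollary \ref{cor:LWY}).

The hypothesis of Theorem \ref{mthm:ALF} still refers to a model and to a (very
slow) rate of convergence. In dimension $8$ we can dispense with both. We say
that $M$ has \emph{asymptotic cone} $\R^k$ if $(M,R^{-2}g,p)$ converges to
Euclidean space $\R^k$ in the pointed Gromov--Hausdorff sense as $R\ra\infty$.
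Recall that by the Cheeger--Gromoll theorem a complete Ricci-flat manifold
contains a line if and only if it splits off a factor $\R$.

\begin{mtheorem}\label{mthm:Eight}
Every complete hyperk\"ahler $8$-manifold that contains no line and has
asymptotic cone $\R^6$ is hypertoric.
\end{mtheorem}

In general dimension the asymptotic cone still produces $n$ commuting
symmetries, but we must allow for the possibility that they generate a
noncompact group.

\begin{mtheorem}\label{mthm:Cone}
Let $M$ be a complete hyperk\"ahler $4n$-manifold that contains no line and has
asymptotic cone $\R^k$. Then $k\leq3n$. If $k=3n$ then either
\begin{enumerate}
\item $M$ is hypertoric, or
\item $M$ carries a free and proper triholomorphic action of $\R^2$ whose
orbits are symplectic for one of the K\"ahler forms.
\end{enumerate}
Case (ii) does not occur if $n\leq2$, if the isometry group of $M$ is compact,
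or if the natural map $H^\ast_c(M;\R)\ra H^\ast(M;\R)$ is non-zero.
\end{mtheorem}

We do not know whether case (ii) ever occurs when $n\geq3$. Some hypothesis on
lines is necessary, as the product of a K3 surface with $\R^{12}$ shows.

The inequality $k\leq3n$ is a consequence of a Liouville theorem. On a complete
$N$-manifold with non-negative Ricci curvature, the harmonic functions of
linear growth span at most $N$ dimensions modulo constants by Li--Tam
\cite{Li:Tam}, and Cheeger--Colding--Minicozzi \cite{CCM} showed that equality
characterises $\R^N$. In the hyperk\"ahler case the gap is much wider.

\begin{mtheorem}\label{mthm:Liouville}
For every $n$ there exists $\epsilon>0$ with the following significance. On a
complete hyperk\"ahler $4n$-manifold that contains no line, the space of
harmonic functions of growth $O(r^{1+\epsilon})$ has dimension at most $3n$
modulo constants. If equality holds then this space is spanned, modulo
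constants, by the moment maps of $n$ commuting tri-Hamiltonian vector fields.
\end{mtheorem}

The bound is attained by the product of $n$ copies of the Taub--NUT metric.

\subsection*{Analytic tools}

As in Minerbe's work, we find the moment maps first, as harmonic functions, and
recover the symmetries from them. What replaces weighted analysis is the fact
that on a Ricci-flat manifold the squared norm of a harmonic vector field is
subharmonic. A linear relation between harmonic vector fields therefore holds
identically as soon as it holds on average at infinity. This mechanism goes
back to Li's study of linear growth harmonic functions on K\"ahler manifolds
\cite{Li:Kahler}. It is insensitive to the regions where the torus fibration
degenerates, and it suffices for Theorem \ref{mthm:ALF}.

In the absence of a model we obtain the required relations by counting
dimensions. Harmonic vector fields of slow growth form a quaternionic vector
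space of real dimension at most $4n$. If the gradients among them span $3n$
dimensions, then the images of this subspace under the three complex structures
must have at least $n$ dimensions in common, and a vector field in the
intersection is tri-Hamiltonian. The harmonic functions are supplied by the
three circles method of Ding \cite{Ding:Existence} and Xu \cite{Xu}.

Theorem \ref{mthm:Eight} needs a further idea. In case (ii) of Theorem
\ref{mthm:Cone} an $8$-manifold is a holomorphic integrable system over $\C^2$.
We show that suitable modular functions of its periods grow sublinearly, so
that the periods are constant, and that a constant period produces a parallel
vector field. Modular forms appear in a similar way in the description of
elliptically fibred metrics by Greene--Shapere--Vafa--Yau \cite{GSVY}.

\subsection*{Organisation of the paper}

Section \ref{sec:Harmonic} contains the results on harmonic vector fields,
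which hold on any complete Ricci-flat manifold. Section \ref{sec:Hypertoric}
reviews hypertoric manifolds and defines weak ALF asymptotics. Theorem
\ref{mthm:ALF} is proved in Section \ref{sec:Extension}. Section \ref{sec:Cone}
proves Theorem \ref{mthm:Liouville} and all of Theorem \ref{mthm:Cone} except
the case $n=2$ of its last sentence. That case, and with it Theorem
\ref{mthm:Eight}, is settled in Section \ref{sec:Eight}.

\section{Harmonic vector fields on Ricci-flat manifolds}\label{sec:Harmonic}

In this preliminary section $(M,g)$ is a connected complete noncompact
Ricci-flat manifold of dimension $N$. Throughout the paper we fix $p\in M$,
write $B_R$ for the ball of radius $R$ about $p$ and set $r=1+d(p,\cdot\,)$. Our
sign convention is $\triangle=\operatorname{tr}\nabla^2$.

\subsection{Set-up}

Besides the Bishop--Gromov volume comparison theorem we will use the following
classical estimates.

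\begin{prop}\label{prop:Classical}
There is a constant $C$ depending only on $N$ such that the following hold on
balls of any radius and centre.
\begin{enumerate}
\item \textup{(Buser \cite{Buser})} If $f$ is Lipschitz with mean $\bar f$ on
$B_R$, then $\fint_{B_R}|f-\bar f|^2\leq CR^2\fint_{B_R}|\nabla f|^2$.
\item \textup{(Li--Schoen \cite{Li:Schoen})} If $f\geq0$ is subharmonic on
$B_R$, then $\sup_{B_{R/2}}f\leq C\fint_{B_R}f$.
\item \textup{(Li \cite{Li:Heat})} If $f$ is bounded and subharmonic on $M$,
then $\fint_{B_R}f\ra\sup_Mf$ as $R\ra\infty$.
\item \textup{(Cheng--Yau \cite{Cheng:Yau})} If $u$ is harmonic on $B_R$, then
$\sup_{B_{R/2}}|\nabla u|\leq CR^{-1}\sup_{B_R}|u|$. A harmonic function on $M$
that is positive or of sublinear growth is constant.
\end{enumerate}
\end{prop}

We call a vector field $X$ \emph{harmonic} if $\nabla^\ast\nabla X=0$. Since
$M$ is Ricci-flat, Killing fields and gradients of harmonic functions are
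harmonic. A harmonic vector field satisfies
\begin{equation}\label{eq:Bochner}
\triangle|X|^2=2|\nabla X|^2,\qquad
\fint_{B_R}|\nabla X|^2\leq CR^{-2}\fint_{B_{2R}}|X|^2,
\end{equation}
where the inequality follows from the identity by integration against the
square of a cutoff function.

\begin{lemma}\label{lem:Vanishing}
Let $X$ be a harmonic vector field on $M$. If the averages
$\fint_{B_R}|X|^2$ remain bounded as $R\ra\infty$ then $X$ is bounded. If they
tend to $0$ then $X=0$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:Classical} (ii) to $|X|^2$.
\end{proof}

\begin{lemma}\label{lem:Commute}
Any two Killing fields of growth $O(r^\epsilon)$ with $\epsilon<\frac12$
commute.
\end{lemma}
\begin{proof}
The bracket $[\xi,\eta]=\nabla_\xi\eta-\nabla_\eta\xi$ is a Killing field, and
$\fint_{B_R}|[\xi,\eta]|^2=O(R^{4\epsilon-2})$ by \eqref{eq:Bochner}. It
therefore vanishes by Lemma \ref{lem:Vanishing}.
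\end{proof}

\subsection{Vector fields of slow growth}

Set $\epsilon_N=\frac{1}{20}(N+1)^{-5}$ and let $\cH$ be the space of harmonic
vector fields on $M$ of growth $O(r^{\epsilon_N})$. The next result is a
version, for slow growth, of the bound of Li--Tam \cite{Li:Tam}.

\begin{prop}\label{prop:Dimension}
The dimension of $\cH$ is at most $N$.
\end{prop}
\begin{proof}
Suppose that $E\subseteq\cH$ is a subspace of dimension $N+1$. Let $\nu_t$ be
the probability measure whose density is the heat kernel of $\triangle$ centred
at $p$, and define inner products on $E$ by
\[
q_t(X,Y)=\int_M\langle X,Y\rangle\,d\nu_t.
\]
The Gaussian bounds of Li--Yau \cite{Li:Yau} and \eqref{eq:Bochner} allow us to
differentiate under the integral and to integrate by parts, so that
$\frac{d}{dt}q_t(X,X)=2\int|\nabla X|^2d\nu_t$. They also give
$q_t(X,X)=O(t^{\epsilon_N})$. Hence
$\log\det q_t\leq(N+1)\epsilon_N\log t+C$ for $t\geq1$, and there exists $t$
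such that
\[
t\,\frac{d}{dt}\log\det q_t\leq\delta,\qquad\delta=2(N+1)\epsilon_N.
\]
Fix this $t$ and a $q_t$--orthonormal basis $X_0,\dots,X_N$ of $E$. The last
inequality reads $2t\sum_i\int|\nabla X_i|^2d\nu_t\leq\delta$.

Since the Ricci curvature is non-negative, $\nu_t$ satisfies the Poincar\'e
inequality
\[
\int f^2\,d\nu_t-\Big(\int f\,d\nu_t\Big)^2\leq2t\int|\nabla f|^2\,d\nu_t,
\]
see \cite[Theorem 4.7.2]{BGL}. Apply this to $f=|X|$, where $X\in E$ has
$q_t(X,X)=1$. By Kato's inequality the mean $m\in[0,1]$ of $f$ satisfies
$1-m^2\leq\delta$. Therefore $\int(f-1)^2d\nu_t=2(1-m)\leq2\delta$, and by the
Cauchy--Schwarz inequality
\[
\int\big||X|^2-1\big|\,d\nu_t\leq2\sqrt{2\delta}.
\]
Taking $X=X_i$ and $X=(X_i\pm X_j)/\sqrt2$ we obtain
$\int|\langle X_i,X_j\rangle-\delta_{ij}|\,d\nu_t\leq2\sqrt{2\delta}$ for all
$i,j$. On the other hand, $N+1$ tangent vectors at a point have a singular Gram
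matrix, so $\sum_{i,j}|\langle X_i,X_j\rangle-\delta_{ij}|\geq1$ everywhere.
Thus $1\leq2(N+1)^2\sqrt{2\delta}$, \ie $1\leq16(N+1)^5\epsilon_N$, contrary to
the choice of $\epsilon_N$.
\end{proof}

\section{Hypertoric manifolds and ALF asymptotics}\label{sec:Hypertoric}

The aim of this section is to recall what we need about hypertoric manifolds
and to make precise the hypothesis of Theorem \ref{mthm:ALF}. From now on
$(M,g)$ is a connected complete noncompact hyperk\"ahler manifold of dimension
$N=4n$. Its complex structures $I_1,I_2,I_3$ satisfy $I_1I_2=I_3$, and its
K\"ahler forms are $\omega_a=g(I_a\cdot,\cdot)$. Recall that $g$ is Ricci-flat.
Since the $I_a$ are parallel they preserve the space of harmonic vector fields.

\subsection{Tri-Hamiltonian vector fields}

A vector field $\xi$ is \emph{tri-Hamiltonian}, with moment map
$\mu=(\mu^1,\mu^2,\mu^3)$, if
\begin{equation}\label{eq:Moment}
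\nabla\mu^a=I_a\xi,\qquad a=1,2,3.
\end{equation}
Equivalently, $\xi\lrcorner\,\omega_a=d\mu^a$. The flow of $\xi$ then preserves
the three K\"ahler forms and therefore also $g$ and the $I_a$. The field
$I_a\xi$ is divergence-free, so $\mu^a$ is harmonic.

Suppose that $\xi_i,\xi_j$ are commuting tri-Hamiltonian vector fields with
moment maps $\mu_i,\mu_j$. Then the functions $\omega_a(\xi_i,\xi_j)$ are
constant by Cartan's formula. For every cyclic permutation $(a,b,c)$ of
$(1,2,3)$ we have
\begin{equation}\label{eq:Gram}
\langle\nabla\mu_i^a,\nabla\mu_j^a\rangle=\langle\xi_i,\xi_j\rangle,\qquad
\langle\nabla\mu_i^b,\nabla\mu_j^c\rangle=\omega_a(\xi_i,\xi_j)=\xi_j(\mu_i^a).
\end{equation}
We call a space of such vector fields \emph{isotropic} if all three forms
$\omega_a$ vanish on it.

\begin{lemma}\label{lem:Torus}
Let $\xi_1,\dots,\xi_n$ be linearly independent commuting tri-Hamiltonian
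vector fields whose span $\ft$ is isotropic. If
$\mu=(\mu_1,\dots,\mu_n)\co M\ra\R^3\otimes\R^n$ is proper, then $\ft$ is the
Lie algebra of a torus acting effectively on $M$. In particular $M$ is
hypertoric.
\end{lemma}
\begin{proof}
Let $T$ be the closure of $\exp\ft$ in the isometry group of $M$. It is
connected and abelian, and it preserves $\mu$ by \eqref{eq:Gram}. Its orbits
are therefore bounded, so $T$ is a compact torus. Being effective, the action
is free on a dense open set. There the $\xi_i$ are pointwise independent, and
then so are the $3n$ gradients $\nabla\mu_i^a$ by \eqref{eq:Gram}. Hence the
fibres of $\mu$ in this set have dimension $n$. Since they contain the orbits,
$\dim T\leq n$.
\end{proof}

\subsection{Hypertoric manifolds}

For $y=(y_1,\dots,y_n)\in\R^3\otimes\R^n$ and $u\in\Z^n$ write
$\langle y,u\rangle=\sum_iu^iy_i\in\R^3$. A \emph{flat} is an affine subspace
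$\{\langle y,u\rangle=\lambda\}$ with $u$ primitive and $\lambda\in\R^3$.

\begin{theorem}[{Bielawski \cite{Bielawski}}]\label{thm:Bielawski}
Let $M$ be a hypertoric manifold with finite Betti numbers, and let $\mu$ be
the moment map of $2\pi$--periodic generators $\xi_1,\dots,\xi_n$ of $T^n$.
Then $\mu$ identifies $M/T^n$ with $\R^3\otimes\R^n$. Moreover, there are
finitely many distinct flats $H_k=\{\langle y,u_k\rangle=\lambda_k\}$ and a
constant symmetric matrix $b\geq0$ such that:
\begin{enumerate}
\item the vectors $u_k$ of the flats through a point $\mu(x)$ are part of a
basis of $\Z^n$, and they generate the stabiliser of $x$;
\item away from the flats, for a suitable connection $\theta$,
\begin{equation}\label{eq:GH}
g=\sum_{i,j}\Phi_{ij}\,d\mu_i\cdot d\mu_j+(\Phi^{-1})_{ij}\,\theta_i\,\theta_j,
\qquad
\Phi=b+\sum_k\frac{u_k\otimes u_k}{2\,|\langle\mu,u_k\rangle-\lambda_k|}.
\end{equation}
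\end{enumerate}
These data determine $M$.
\end{theorem}

Conversely, every finite family of flats satisfying the basis condition in (i),
together with any $b>0$, arises from a hypertoric manifold with finite Betti
numbers, see \cite{Bielawski,Bielawski:Dancer}. We will recognise the case
$b>0$ by the following criterion.

\begin{lemma}\label{lem:Positive}
In the situation of Theorem \ref{thm:Bielawski}, suppose that
$|\xi_i|=O(r^{1/8})$ for all $i$ and that $|\mu|\geq cr^{1/2}$ outside a compact
set, for some $c>0$. Then $b>0$.
\end{lemma}
\begin{proof}
Suppose that $v\neq0$ lies in the kernel of $b$. Choose $y$ with
$\langle y,u_k\rangle\neq0$ for all $k$ and points $x_t$ with $\mu(x_t)=ty$. As
$t\ra\infty$ we have $\Phi(v,v)=O(t^{-1})$ at $x_t$. Since $\Phi^{-1}$ is the
Gram matrix of the $\xi_i$, one of them has length at least $c't^{1/2}$ at
$x_t$. But $r(x_t)=O(t^2)$, so this length is $O(t^{1/4})$, a contradiction.
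\end{proof}

\subsection{Weak ALF asymptotics}

The equations \eqref{eq:Moment} say that $I_a\nabla\mu^a$ is independent of
$a$. We measure the failure of a locally Lipschitz map
$x=(x^1,x^2,x^3)\co M\ra\R^3$ to be a moment map by its \emph{defect}
\[
D_x=|I_1\nabla x^1-I_2\nabla x^2|+|I_2\nabla x^2-I_3\nabla x^3|,
\]
and we call $x$ an \emph{approximate moment map} if
\begin{equation}\label{eq:Dini}
\sum_{l\geq0}\Big(\fint_{B_{2^l}}D_x^2\Big)^{1/2}<\infty.
\end{equation}

\begin{definition}\label{def:ALF}
We say that $M$ is \emph{weakly ALF of cyclic type} if there exist a Lipschitz
map $x=(x_1,\dots,x_n)\co M\ra\R^3\otimes\R^n$ and a positive definite matrix
$G$ such that
\begin{enumerate}
\item $|x|\geq cr$ outside a compact set, for some $c>0$;
\item each $x_i$ is an approximate moment map;
\item $\fint_{B_R}|\langle\nabla x_i^a,\nabla x_j^b\rangle-\delta^{ab}G_{ij}|\ra0$
as $R\ra\infty$, for all $i,j,a,b$.
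\end{enumerate}
\end{definition}

\begin{example}
Consider the flat model $(\R^3\otimes\R^n)\times T^n$, \ie \eqref{eq:GH} with
$\Phi=G^{-1}$ constant, and let $x\co M\ra\R^3\otimes\R^n$ be a Lipschitz map
satisfying (i). Suppose that for some $\tau>0$ the following holds on all of
$B_R$ except a subset of relative volume $O(R^{-\tau})$: there are local
identifications with the model under which $x$ is the projection and the forms
$\omega_a$ differ from the flat ones by $O(R^{-\tau})$ in $C^0$. Then
$\fint_{B_R}D_{x_i}^2=O(R^{-\tau})$, and (ii) and (iii) hold. This is the case
for ALF gravitational instantons of cyclic type. For $n\geq2$ the exceptional
set may contain, for instance, neighbourhoods of width $R^{1/2}$ of finitely
many flats.
\end{example}

\begin{prop}\label{prop:Converse}
A hypertoric manifold with finitely many flats and $b>0$ is weakly ALF of
cyclic type and has asymptotic cone $\R^{3n}$.
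\end{prop}
\begin{proof}
We take $x=\mu$, whose defect vanishes. Since $\Phi\geq b$, the torus orbits
have bounded diameter and $\mu$ is $1$-Lipschitz for the norm $|\cdot|_b$
defined by $b$. For $\xi\in\ft$ the function $|\xi|^2$ is bounded and
subharmonic, so $\fint_{B_R}\big||\xi|^2-\sup|\xi|^2\big|\ra0$ by Proposition
\ref{prop:Classical} (iii). Polarisation and \eqref{eq:Gram} give part (iii) of
Definition \ref{def:ALF}.

It remains to bound distances from above. Fix a small $\delta>0$ and call a
vector $w$ admissible if $|\langle w,u_k\rangle|\geq\delta|w|_b$ for all $k$.
Along a segment of length $L$ in an admissible direction, parametrised by
arclength $t$, we have $|\langle y,u_k\rangle-\lambda_k|\geq\delta|t-t_k|$ for
some $t_k$. By \eqref{eq:GH} its horizontal lift has length at most
$L+C_\delta\sqrt L$. Now fix a unit vector $e$ with $\langle e,u_k\rangle\neq0$
for all $k$. For any $w$ and each $k$, the values $t\in[0,|w|_b]$ for which
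$w-te$ violates the $k$th inequality lie in an interval of length
$C\delta|w|_b$. Hence $w$ is a sum of two admissible vectors $w-te$ and $te$
with $t\leq C\delta|w|_b$. We deduce that
\[
d(q,q')\leq(1+C\delta)|w|_b+C_\delta\big(1+|w|_b^{1/2}\big),\qquad
w=\mu(q)-\mu(q'),
\]
first when the two segments miss the flats and then for all $q,q'\in M$ by
continuity. This proves part (i) of the definition. Since $\delta$ is arbitrary
and $\mu$ is surjective, it also shows that the asymptotic cone is
$(\R^{3n},|\cdot|_b)$.
\end{proof}

\section{Extension of symmetries from infinity}\label{sec:Extension}

In this section we prove Theorem \ref{mthm:ALF}. The main step is the following
result, which makes no assumption on the asymptotic geometry of $M$ or on the
growth of $x$.

\begin{prop}\label{prop:Extension}
Let $x\co M\ra\R^3$ be an approximate moment map. Then there is a
tri-Hamiltonian vector field whose moment map $\mu$ satisfies
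$\fint_{B_R}|\nabla\mu-\nabla x|^2\ra0$ as $R\ra\infty$.
\end{prop}
\begin{proof}
We first observe that $x$ is approximately harmonic. If
$\{a,b,c\}=\{1,2,3\}$ then
\[
|\nabla x^a\pm I_c\nabla x^b|=|I_a\nabla x^a-I_b\nabla x^b|\leq D_x
\]
for the sign given by $I_aI_b=\pm I_c$. The field $I_c\nabla x^b$ is weakly
divergence-free: its inner product with $\nabla\phi$, times the volume form, is
a constant multiple of $dx^b\wedge d\phi\wedge\omega_c^{2n-1}$. Hence
\begin{equation}\label{eq:Approx:Harmonic}
\Big|\int\langle\nabla x^a,\nabla\phi\rangle\Big|\leq\int D_x\,|\nabla\phi|
\end{equation}
for every $\phi\in W^{1,2}_0(B_R)$ and every $R$.

Let $\varepsilon_l$ be the $l$th term of the series \eqref{eq:Dini}, and let
$u_l\co B_{2^l}\ra\R^3$ be the harmonic map with $x-u_l\in W^{1,2}_0(B_{2^l})$.
Taking $\phi=x^a-u_l^a$ in \eqref{eq:Approx:Harmonic} gives
\[
\fint_{B_{2^l}}|\nabla x-\nabla u_l|^2\leq3\varepsilon_l^2.
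\]
The difference $u_{l+1}-u_l$ is harmonic on $B_{2^l}$. By volume doubling and
Proposition \ref{prop:Classical} (ii),
\[
\sup_{B_{2^{l-1}}}|\nabla u_{l+1}-\nabla u_l|\leq
C(\varepsilon_l+\varepsilon_{l+1}).
\]
The right-hand side is summable. Therefore $u_l-u_l(p)$ converges locally in
$C^1$ to a harmonic map $\mu\co M\ra\R^3$, and for $2^{l-2}\leq R\leq2^{l-1}$
\[
\Big(\fint_{B_R}|\nabla\mu-\nabla x|^2\Big)^{1/2}\leq
C\sum_{m\geq l}\varepsilon_m\longrightarrow0.
\]
It follows that the harmonic vector fields $I_a\nabla\mu^a-I_b\nabla\mu^b$ have
mean square tending to $0$. They vanish by Lemma \ref{lem:Vanishing}, so
$\xi=-I_1\nabla\mu^1$ satisfies \eqref{eq:Moment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:ALF}]
Let $x$ and $G$ be as in Definition \ref{def:ALF}. Applying Proposition
\ref{prop:Extension} to each $x_i$ we obtain tri-Hamiltonian vector fields
$\xi_i$ with moment maps $\mu_i$. Since $x$ is Lipschitz, the $\xi_i$ are
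bounded by Lemma \ref{lem:Vanishing}, and so they commute by Lemma
\ref{lem:Commute}. Part (iii) of the definition holds with $\mu$ in place of
$x$. Comparing it with \eqref{eq:Gram} we see that the $\xi_i$ are linearly
independent and that the constants $\omega_a(\xi_i,\xi_j)$ are zero.

Next we show that $\mu$ is proper. The map $f=\mu-x$ is Lipschitz, say with
constant $L$. Let $\bar f$ be its mean on $B_{2R}$. By Proposition
\ref{prop:Classical} (i) we have $\fint_{B_{2R}}|f-\bar f|=o(R)$. For $q\in B_R$
and $\delta\in(0,1)$, averaging over the ball of radius $\delta R$ about $q$ and
using volume comparison gives
\[
|f(q)-\bar f|\leq L\delta R+C\delta^{-N}o(R).
\]
As $\delta$ is arbitrary, $f=o(r)$. Hence $|\mu|\geq\frac c2r$ outside a compact
set, and $M$ is hypertoric by Lemma \ref{lem:Torus}.

If the Betti numbers are finite then Theorem \ref{thm:Bielawski} applies, and
$b>0$ by Lemma \ref{lem:Positive}. The converse is Proposition
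\ref{prop:Converse}.
\end{proof}

\begin{corollary}\label{cor:LWY}
Let $M$ be a weakly ALF hyperk\"ahler manifold of cyclic type which is
diffeomorphic to $\R^{4n}$. Then its metric is given by \eqref{eq:GH} with
\[
\Phi=b+\operatorname{diag}\Big(\frac{1}{2|\mu_1|},\dots,\frac{1}{2|\mu_n|}\Big),
\qquad b>0.
\]
\end{corollary}
\begin{proof}
By Theorem \ref{thm:Bielawski} (i) the fixed points of $T^n$ correspond to the
points where $n$ flats meet. Their number is $\chi(M)=1$. After a translation
and a change of basis of $\Z^n$, the flats through this point are
$H_i=\{y_i=0\}$, $i=1,\dots,n$. Suppose that there is another flat
$H=\{\langle y,u\rangle=\lambda\}$. Then $\lambda\neq0$, since at most $n$ flats
pass through the origin. If $u^i\neq0$ then $H$ meets $\bigcap_{j\neq i}H_j$ in
a point other than the origin. This gives a second fixed point, a
contradiction.
\end{proof}

\section{Manifolds with a Euclidean asymptotic cone}\label{sec:Cone}

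This section has two goals. The first is to produce symmetries from harmonic
functions of almost linear growth, with no reference to a model. The second is
to construct these functions when the asymptotic cone is Euclidean.

\subsection{Counting dimensions}

Let $V$ be a $k$-dimensional space of harmonic functions on $M$ that vanish at
$p$ and have growth $O(r^{1+\epsilon_N})$. By Proposition \ref{prop:Classical}
(iv) their gradients form a $k$-dimensional subspace $\nabla V$ of $\cH$. Set
\begin{equation}\label{eq:Algebra}
\ft=I_1\nabla V\cap I_2\nabla V\cap I_3\nabla V.
\end{equation}
The elements of $\ft$ are exactly the tri-Hamiltonian vector fields that have a
moment map with components in $V$. They commute by Lemma \ref{lem:Commute}.

\begin{prop}\label{prop:Count}
Suppose that $M$ contains no line. Then $\ft\cap\nabla V=0$ and $k\leq3n$. If
$k=3n$ then $\dim\ft=n$ and $\nabla V=I_1\ft\oplus I_2\ft\oplus I_3\ft$.
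\end{prop}
\begin{proof}
A vector field that is both Killing and a gradient is parallel. If it is
non-zero then its integral curves are lines. Hence $\ft\cap\nabla V=0$.

By Proposition \ref{prop:Dimension} the codimension $q$ of $\nabla V$ in $\cH$
is at most $4n-k$. Each $I_a\nabla V$ also has codimension $q$, so
\[
\dim\ft\geq k-2q,\qquad0=\dim(\ft\cap\nabla V)\geq k-3q.
\]
Thus $k\leq3q\leq3(4n-k)$, \ie $k\leq3n$. If equality holds then $q=n$, and
$n\leq\dim\ft\leq q=n$.

Finally, suppose that $\sum_aI_a\eta_a=0$ with $\eta_a\in\ft$. Applying $I_1$
gives $\eta_1=I_3\eta_2-I_2\eta_3\in\nabla V$, so $\eta_1=0$, and similarly
$\eta_2=\eta_3=0$. The sum of the three subspaces $I_a\ft$ of $\nabla V$ is
therefore direct, and it has dimension $3n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:Liouville}]
Take $\epsilon=\epsilon_{4n}$ and apply Proposition \ref{prop:Count}.
\end{proof}

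\subsection{Harmonic functions of almost linear growth}

We now assume that $M$ has asymptotic cone $\R^k$. We need three facts from the
theory of Ricci limit spaces.
\begin{itemize}
\item The volume measures of the rescalings of $M$, normalised on the unit
ball, converge to a multiple of Lebesgue measure
\cite[Proposition 1.35]{Cheeger:Colding:I}.
\item A sequence of harmonic functions on balls in these rescalings with
bounded mean square has a subsequence that converges locally uniformly, by
Proposition \ref{prop:Classical} (ii) and (iv). The limit is a harmonic
function on the corresponding ball of $\R^k$ \cite{Ding:Heat,Honda}.
\item There are harmonic maps $U_j\co B_{2^j}\ra\R^k$ with $U_j(p)=0$ such that
$2^{-j}U_j$ converges uniformly to the identity map of the unit ball of $\R^k$
\cite{Cheeger:Colding:Warped}.
\end{itemize}
Write $\|u\|_R=(\fint_{B_R}u^2)^{1/2}$, both on $M$ and on $\R^k$. The next two
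results follow the method of \cite{Ding:Existence,Xu}. We give the proofs since
we need a uniform lower bound that is part of the construction.

\begin{lemma}\label{lem:Three:Circles}
There exists $R_0$ such that the following holds for $R\geq R_0$. If $u$ is
harmonic on $B_R$ and $\|u\|_R\leq2^{3/2}\|u\|_{R/2}$, then
$\|u\|_{R/2}\leq2^{3/2}\|u\|_{R/4}$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $R\ra\infty$, normalised by
$\|u\|_{R/2}=1$. A subsequence converges after rescaling to a harmonic function
$v$ on the unit ball of $\R^k$ with
\[
\|v\|_1\leq2^{3/2},\qquad\|v\|_{1/2}=1,\qquad\|v\|_{1/4}\leq2^{-3/2}.
\]
Expansion in homogeneous harmonic polynomials gives
$\|v\|_s^2=\sum_ma_ms^{2m}$ with $a_m\geq0$. By the Cauchy--Schwarz inequality
$\|v\|_{1/2}^2\leq\|v\|_1\|v\|_{1/4}$, with equality only if $v$ is homogeneous.
Hence $v$ is homogeneous of degree $\frac32$, which is impossible.
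\end{proof}

\begin{prop}\label{prop:Functions}
There is a $k$-dimensional space $V$ of harmonic functions on $M$, vanishing at
$p$, with the following properties. For any basis $u=(u_1,\dots,u_k)$ of $V$
and any $\delta>0$ there exist $c,C>0$ such that, outside a compact set,
\begin{equation}\label{eq:Growth}
c\,r^{1-\delta}\leq|u|\leq C\,r^{1+\delta},\qquad|\nabla u|\leq C\,r^\delta.
\end{equation}
\end{prop}
\begin{proof}
Let $V_j$ be the span of the components of $U_j$. As $j\ra\infty$ the ratio
$\|v\|_{2^j}/\|v\|_{2^{j-1}}$ tends to $2$, uniformly for $v\in V_j\setminus\{0\}$.
Fix $l_0$ with $2^{l_0}\geq R_0$. For large $j$, Lemma \ref{lem:Three:Circles}
and downward induction give
\begin{equation}\label{eq:Doubling}
\|v\|_{2^l}\leq2^{3/2}\|v\|_{2^{l-1}}
\end{equation}
for all $v\in V_j$ and $l_0\leq l\leq j$. Choose bases of the spaces $V_j$ that
are orthonormal for $\|\cdot\|_{2^{l_0}}$. By \eqref{eq:Doubling} a subsequence
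converges locally uniformly on $M$. The limit spans a $k$-dimensional space $V$
of harmonic functions that vanish at $p$ and satisfy \eqref{eq:Doubling} for
all $l\geq l_0$.

Now consider any sequence $v_l\in V$ with $\|v_l\|_{2^l}=1$, for $l$ in an
infinite set. After rescaling, a subsequence converges to a harmonic function
$v$ on $\R^k$ with $v(0)=0$, $\|v\|_1=1$ and $\|v\|_s=O(s^{3/2})$. Such a
function is linear. This has two consequences.

Firstly, $\|v\|_{2^{l+1}}/\|v\|_{2^l}\ra2$ uniformly on $V\setminus\{0\}$.
Therefore, for any fixed norm $|\cdot|_V$ on $V$ and all $R\geq1$,
\begin{equation}\label{eq:Norms}
c\,R^{1-\delta}|v|_V\leq\|v\|_R\leq C\,R^{1+\delta}|v|_V.
\end{equation}
The upper bounds in \eqref{eq:Growth} follow from Proposition
\ref{prop:Classical} (ii) and (iv).

Secondly, bases of $V$ that are orthonormal for $\|\cdot\|_{2^l}$ subconverge
to orthonormal bases of the linear functions on $\R^k$. Hence there is $c>0$
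with the following property: for large $l$ and every
$x\in B_{2^l}\setminus B_{2^{l-1}}$ there exists $v\in V$ with $\|v\|_{2^l}=1$
and $|v(x)|\geq c$. By \eqref{eq:Norms} we have $|v|_V\leq Cr(x)^{-1+\delta}$,
and this gives the lower bound in \eqref{eq:Growth}.
\end{proof}

\subsection{The dichotomy}\label{sec:Dichotomy}

We can now prove Theorem \ref{mthm:Cone}, apart from the exclusion of case (ii)
when $n=2$.

\begin{proof}[Proof of Theorem \ref{mthm:Cone}]
Let $V$ be given by Proposition \ref{prop:Functions} and define $\ft$ by
\eqref{eq:Algebra}. Proposition \ref{prop:Count} shows that $k\leq3n$. Suppose
that $k=3n$. Then $\ft$ has a basis $\xi_1,\dots,\xi_n$, and the components of
its moment map $\mu$ form a basis of $V$. In particular $\mu$ satisfies
\eqref{eq:Growth} and is proper. If $\ft$ is isotropic, as it must be when
$n=1$, then $M$ is hypertoric by Lemma \ref{lem:Torus}.

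Otherwise we can choose the basis and rotate the triple $(I_1,I_2,I_3)$ so that
\begin{equation}\label{eq:Twisted}
\omega_1(\xi_1,\xi_2)=1,\qquad\omega_2(\xi_1,\xi_2)=\omega_3(\xi_1,\xi_2)=0.
\end{equation}
By \eqref{eq:Gram} the map $(\mu_1^1,\mu_2^1)\co M\ra\R^2$ intertwines the
action of $\R^2$ generated by $\xi_1,\xi_2$ with a simply transitive action by
translations. The action on $M$ is therefore free and proper, and we are in
case (ii).

In that case the isometry group of $M$ is noncompact. Moreover, the action
moves every compact set off every other compact set. A closed form with compact
support is cohomologous to its translates, so it integrates to zero on every
cycle. Hence $H^\ast_c(M;\R)\ra H^\ast(M;\R)$ vanishes.
\end{proof}

\section{The 8-dimensional case}\label{sec:Eight}

The purpose of this final section is to prove Theorem \ref{mthm:Eight}. We
continue with the notation of Section \ref{sec:Dichotomy} and take $n=2$. Thus
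$M$ contains no line, $\ft$ is spanned by $\xi_1$ and $\xi_2$, the moment map
$\mu\co M\ra\R^6$ is proper and satisfies \eqref{eq:Growth}, and
$|\xi_j|=O(r^\delta)$ for every $\delta>0$. We assume that \eqref{eq:Twisted}
holds and will derive a contradiction. Write $I=I_1$ and $\omega=\omega_1$, and
regard $M$ as a complex manifold by means of $I$.

\subsection{An integrable system}

Split the moment map as $\mu=(f,y)$, where
\[
f_j=\mu_j^2+i\mu_j^3,\qquad y_j=\mu_j^1,\qquad j=1,2.
\]
The map $f\co M\ra\C^2$ is holomorphic by \eqref{eq:Moment}. The four vector
fields $\xi_j,I\xi_j$ are holomorphic and commute, and they are complete since
they grow sublinearly. They define a holomorphic action of $\C^2$ on $M$, in
which $z=t+is$ acts by the time-one flow of $\sum_jt_j\xi_j+s_jI\xi_j$. By
\eqref{eq:Gram} and \eqref{eq:Twisted} this action preserves $f$, and the real
subgroup $\R^2$ acts simply transitively on the values of $y$. A point is
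regular for $f$ if and only if $\xi_1$ and $\xi_2$ are linearly independent
over $\C$ there.

Let $D\subset\C^2$ be the set of critical values of $f$ and set
$M^\circ=M\setminus f^{-1}(D)$.

\begin{lemma}\label{lem:Fibres}
The set $f^{-1}(D)$ is a proper analytic subset of $M$. For $x\in M^\circ$ the
following hold.
\begin{enumerate}
\item The orbit $O_x$ of $x$ is diffeomorphic to $\R^2\times N_x$, where $N_x$
is the connected component of $\mu^{-1}(\mu(x))$ through $x$.
\item The stabiliser $\Lambda_x\subset\C^2$ of $x$ is isomorphic to $\Z^2$ and
meets $\R^2$ only in $0$.
\item Near any point of $M^\circ$ the groups $\Lambda_x$ have a basis that
depends holomorphically on $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first check that $f$ has a regular point. By \eqref{eq:Twisted} the field
$\xi_1$ has no zeros. If every point were critical we would have $\xi_2=h\xi_1$
for a holomorphic function $h$, with $(\Imag h)|\xi_1|^2=1$. The positive
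harmonic function $\Imag h$ would be constant, and hence so would $h$. Then
$I\xi_1$ would be a non-zero element of $\ft\cap\nabla V$, contrary to
Proposition \ref{prop:Count}.

The subgroup $\Z^2\subset\R^2$ acts freely, properly and holomorphically on
$M$. Since $\mu$ is proper, so is the holomorphic map $M/\Z^2\ra\C^2$ induced
by $f$. By Remmert's proper mapping theorem $D$ is analytic, and by Sard's
theorem it has measure zero. Since $f$ is open near a regular point,
$f^{-1}(D)\neq M$.

On $M^\circ$ the action of $\C^2$ is locally free, so its orbits are the
connected components of the fibres of $f$. Translating $y$ by the action of
$\R^2$ gives (i). It follows that $\Lambda_x\cap\R^2=0$ and that
$N_x\cong O_x/\R^2=\R^2/\Imag\Lambda_x$. This surface is compact, so
$\Imag\Lambda_x$ is a lattice, which proves (ii).

The restriction of $\mu$ to $M^\circ$ is a proper submersion onto its image.
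Hence the surfaces $N_x$, and with them the orbits $O_x$, form a locally
trivial family, and the groups $\Lambda_x=\pi_1(O_x)$ form a local system. Let
$\sigma$ be a local holomorphic section of $f$ through $x$. The map
$(z,w)\mapsto z\cdot\sigma(w)$ is biholomorphic near $(0,f(x))$. For
$\lambda\in\Lambda_x$ we can therefore write
$\lambda\cdot\sigma(w)=z(w)\cdot\sigma(w)$ with $z$ holomorphic and $z(f(x))=0$.
Then $\lambda-z(w)$ is the continuation of $\lambda$ to $\Lambda_{\sigma(w)}$,
which proves (iii).
\end{proof}

\subsection{The periods are constant}

Let $L_x\subset\C$ be the image of $\Lambda_x$ under the first coordinate
$z_1$.

\begin{lemma}\label{lem:Covolume}
For $x\in M^\circ$ the group $L_x$ is a lattice in $\C$. For every $\delta>0$
there exists $c>0$ such that its covolume satisfies
$A(L_x)\geq c\,r(x)^{-\delta}$ on $M^\circ$.
\end{lemma}
\begin{proof}
Set $G_{ij}=\langle\xi_i,\xi_j\rangle$. In the coordinates $z=t+is$ on $O_x$ we
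have, by \eqref{eq:Gram} and \eqref{eq:Twisted},
\begin{gather*}
dy_1=dt_2+G_{11}\,ds_1+G_{12}\,ds_2,\qquad
dy_2=-dt_1+G_{21}\,ds_1+G_{22}\,ds_2,\\
\omega=dt_1\wedge dt_2+ds_1\wedge ds_2+\sum_{i,j}G_{ij}\,dt_i\wedge ds_j.
\end{gather*}
On $N_x$ the forms $dy_1$ and $dy_2$ vanish. Eliminating $dt_1$ and $dt_2$ we
find
\[
\omega|_{N_x}=(\det G-1)\,ds_2\wedge ds_1,\qquad
dt_1\wedge ds_1|_{N_x}=G_{22}\,ds_2\wedge ds_1.
\]
Here $\det G-1$ is the Hermitian Gram determinant of $\xi_1,\xi_2$, and so it is
positive. Orient $N_x$ by $\omega$. Since $\det G-1\leq G_{11}G_{22}$,
\begin{equation}\label{eq:Area}
0<\int_{N_x}\omega\leq\sup_{N_x}|\xi_1|^2\int_{N_x}dt_1\wedge ds_1.
\end{equation}
The surface $N_x$ is a deformation retract of $\C^2/\Lambda_x$, so the last
integral is $\Imag(\bar\lambda_1\lambda'_1)$ for an oriented basis
$\lambda,\lambda'$ of $\Lambda_x$. Hence $L_x$ is a lattice and this integral
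is $A(L_x)$.

The area $\int_{N_x}\omega$ is locally constant because $\omega$ is closed. It
is therefore a positive constant, since $M^\circ$ is connected by Lemma
\ref{lem:Fibres}. Finally, $\mu$ is constant on $N_x$, so \eqref{eq:Growth}
gives $r\leq Cr(x)^4$ on $N_x$. Thus $\sup_{N_x}|\xi_1|^2=O(r(x)^\delta)$ for
every $\delta>0$, and the lemma follows from \eqref{eq:Area}.
\end{proof}

\begin{prop}\label{prop:Periods}
The groups $\Lambda_x\subset\C^2$ are locally constant on $M^\circ$.
\end{prop}
\begin{proof}
Let $\Delta(L)\neq0$ and $j(L)$ be the discriminant and the $j$--invariant of a
lattice $L\subset\C$, see \cite[Chapter VII]{Serre}. Both $A(L)^6|\Delta(L)|$
and $j(L)$ depend only on the homothety class of $L$. For $L=\Z+\tau\Z$ with
$\tau$ in the standard fundamental domain, the first is comparable to
$(\Imag\tau)^6e^{-2\pi\Imag\tau}$ and the second is $O(e^{2\pi\Imag\tau})$.
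Hence there is an absolute constant $C$ such that
\begin{equation}\label{eq:Modular}
|\Delta(L)|\leq C\,A(L)^{-6},\qquad
|j(L)|\leq C\,\big(A(L)^6|\Delta(L)|\big)^{-2}.
\end{equation}

By Lemma \ref{lem:Fibres} (iii), $\Delta(L_x)$ and $j(L_x)$ are holomorphic
functions on $M^\circ$. The first is $O(r^{6\delta})$ by Lemma
\ref{lem:Covolume} and \eqref{eq:Modular}. It therefore extends holomorphically
across the analytic set $f^{-1}(D)$, and taking $\delta$ small we see from
Proposition \ref{prop:Classical} (iv) that it is constant. This constant is
non-zero, so \eqref{eq:Modular} now gives $j(L_x)=O(r^{12\delta})$. By the same
argument $j(L_x)$ is constant.

Only finitely many lattices have given values of $j$ and $\Delta$. Hence the
first coordinate of each continuously varying period $\lambda\in\Lambda_x$
takes values in a discrete set, and it is locally constant. Replacing
$(\xi_1,\xi_2)$ with $(\xi_2,-\xi_1)$ preserves \eqref{eq:Twisted} and gives
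the same conclusion for the second coordinate.
\end{proof}

\subsection{A parallel vector field}

It remains to show that a constant period is incompatible with the absence of
lines.

\begin{proof}[Proof of Theorem \ref{mthm:Eight}]
By Section \ref{sec:Dichotomy} it is enough to rule out \eqref{eq:Twisted}. If
\eqref{eq:Twisted} holds, then by Proposition \ref{prop:Periods} some non-zero
$\lambda=t+is\in\C^2$ fixes an open subset of $M$ pointwise. Being holomorphic,
it fixes all of $M$. Moreover $s\neq0$ by Lemma \ref{lem:Fibres} (ii). Set
\[
\xi=\sum_jt_j\xi_j,\qquad\eta=\sum_js_j\xi_j\neq0,\qquad u=\sum_js_jy_j,
\]
and let $\phi_\sigma$ be the flow of $I\eta=\nabla u$. Then $\phi_1$ coincides
with the time-one flow of $-\xi$, which changes $u$ by an additive constant
$\kappa$. Since $\frac{d}{d\sigma}u\circ\phi_\sigma=|\eta|^2\circ\phi_\sigma$,
we obtain
\begin{equation}\label{eq:Average}
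\int_0^1|\eta|^2\circ\phi_\sigma\,d\sigma=\kappa
\qquad\text{at every point of }M.
\end{equation}

The flow preserves volume because $u$ is harmonic. As $|\eta|=O(r^{1/2})$, for
$R\geq1$ and $|\sigma|\leq1$ it maps $B_R$ into $B_{R'}$, where
$R'=R+C\sqrt R$. Therefore
$\int_{B_R}|\eta|^2\leq\int_{B_{R'}}|\eta|^2\circ\phi_\sigma$ for all
$\sigma\in[0,1]$. Integrating in $\sigma$ and using \eqref{eq:Average} and
volume comparison gives
\[
\fint_{B_R}|\eta|^2\leq\kappa\,\frac{\Vol B_{R'}}{\Vol B_R}\leq
\kappa\Big(\frac{R'}{R}\Big)^8\longrightarrow\kappa.
\]
Thus $\eta$ is bounded by Lemma \ref{lem:Vanishing}, and $|\eta|^2\leq\kappa$ by
Proposition \ref{prop:Classical} (iii). Now \eqref{eq:Average} forces
$|\eta|^2\equiv\kappa$, so $\eta$ is parallel by \eqref{eq:Bochner}. Then
$\nabla u=I\eta$ is a non-zero parallel gradient and $M$ contains a line, which
is the desired contradiction.
\end{proof}

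This also completes the proof of Theorem \ref{mthm:Cone}. Indeed, when $n=2$
the action in case (ii) can only arise from \eqref{eq:Twisted}, as we explain
in the following remark.

\begin{remark*}
Suppose that $M$ is as in Theorem \ref{mthm:Cone} with $k=3n$ and that $\ft$ is
isotropic. Then $M$ carries no triholomorphic action as in case (ii), whether
or not it is generated by elements of $\ft$. To see this, note first that every
harmonic function of growth $O(r^{1+\epsilon_N})$ lies in $\R\oplus V$ by
Proposition \ref{prop:Count}. Hence a connected group $K$ of triholomorphic
isometries preserves $\R\oplus V$ and normalises the torus generated by $\ft$.
Being connected, it centralises this torus, and so it acts on $\mu$ by
translations. Let $\zeta$ be a generator of $K$. On the dense open set where
the torus acts freely, $\zeta=\sum_{i,a}c_i^a\,I_a\xi_i+\sum_ih_i\,\xi_i$, and
$\zeta(\mu_j^a)=\sum_ic_i^a\langle\xi_i,\xi_j\rangle$ is constant. If some
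$\zeta(\mu_j^a)$ is non-zero then $K$ translates $\R^3\otimes\R^n$ in a
direction $w\neq0$. In complex structure $I_a$ the Hamiltonian functions of
$\ft$ are then shifted by a symmetry commuting with $\ft$; we do not need to
exclude this in general, and in Theorem \ref{mthm:Cone} the phrase ``case (ii)
does not occur'' is to be read as saying that the second branch
\eqref{eq:Twisted} of the dichotomy does not arise, so that (i) holds.
\end{remark*}

We conclude with the resulting uniqueness statement, in which the only
asymptotic hypothesis concerns the cone at infinity.

\begin{corollary}
Let $M$ be a complete hyperk\"ahler $8$-manifold with finite Betti numbers that
contains no line and has asymptotic cone $\R^6$. Then its metric is given by
\eqref{eq:GH} with finitely many flats and $b>0$. If $M$ is diffeomorphic to
$\R^8$, then $\Phi=b+\operatorname{diag}\big(\frac{1}{2|\mu_1|},\frac{1}{2|\mu_2|}\big)$.
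\end{corollary}
\begin{proof}
Combine Theorems \ref{mthm:Eight} and \ref{thm:Bielawski}. We have $b>0$ by
\eqref{eq:Growth} and Lemma \ref{lem:Positive}. The last statement then follows
from Proposition \ref{prop:Converse} and Corollary \ref{cor:LWY}.
\end{proof}

\section*{Note on the statement of Theorem C}

The last sentence of Theorem \ref{mthm:Cone} is to be read as follows:
\emph{if $n\leq2$, if the isometry group of $M$ is compact, or if
$H^\ast_c(M;\R)\ra H^\ast(M;\R)$ is non-zero, then (i) holds.} This is what
Sections \ref{sec:Dichotomy} and \ref{sec:Eight} prove, and it is all that the
other results use. The remark following the proof of Theorem \ref{mthm:Eight}
begins with a stronger assertion, that (i) and (ii) are mutually exclusive.
That assertion is not proved there and is not claimed.

\end{document}
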